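\documentclass[a4paper,10pt]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{intro-question}{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\Heeg}{\mathrm{Heeg}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
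\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\nrd}{nrd}

\begin{document}

\title{Heegner points in subgroups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the Heegner points on a modular or Shimura curve which a parametrization of an elliptic curve, or of any
abelian variety, sends into a given subgroup of finite rank. Buium and Poonen proved that there are finitely many.
We show that, for each rank, their number is bounded by an effectively computable power of the level. The bound
depends neither on the subgroup, nor on the abelian variety, nor on the degree of the parametrization, and all
imaginary quadratic fields and all conductors are counted together.
\end{abstract}

\maketitle

\section*{Introduction}

This article is concerned with linear relations among Heegner points, and with how many such relations there can be
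when the level of the underlying curve grows.

We begin with the basic example. Let $E/\Q$ be an elliptic curve of conductor $N_E$, with modular parametrization
$\pi:X_0(N_E)\to E$. By a \emph{Heegner point} we mean any point with complex multiplication, with no restriction on
its quadratic field or its conductor. Nekov\'a\v r and Schappacher \cite{NS} studied the Heegner points whose image
is torsion, and obtained a finiteness theorem for them. Buium and Poonen \cite{BP1} proved, for modular and Shimura
curves alike, that every subgroup $\Gamma\subseteq E(\bar\Q)$ of finite rank contains the images of only finitely many
Heegner points. Pila and Tsimerman \cite{PT} then showed that the number of these points is bounded in terms of the
rank of $\Gamma$ and of the parametrization $\pi$.

In these results $\pi$ is fixed, and the bounds of \cite{BP1} and \cite{PT} are not effective. Dependence on $\pi$ is
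a serious matter, since the general estimates for its degree and for the height of $E$ are very weak: the bound of
Murty--Pasten \cite{MP} for the degree is exponential in $N_E\log N_E$. For curves of genus at least two, uniform
statements are provided by the work of Dimitrov--Gao--Habegger \cite{DGH} on Mazur's question and by its sequels.
They give nothing here, because $\pi$ is surjective and $\pi^{-1}(\Gamma)$ is infinite as soon as $\Gamma$ is.
The counterpart of Mazur's question for Heegner points, which the above works leave open, is the following.

\begin{intro-question}
Can the number of Heegner points sent into a subgroup of rank $r$ be bounded effectively in terms of $r$ and the
level alone? Can the bound be taken polynomial in the level?
\end{intro-question}

We answer both parts affirmatively. Let $B$ be an indefinite rational quaternion algebra of discriminant
$\Delta\geq1$, let $n\geq3$, and let $X$ be a geometric component of the Shimura curve of full level $n$ attached to a
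maximal order of $B$. It is defined over $\Q(\mu_n)$, and for $\Delta=1$ it is the modular curve $X(n)$. Put
$N=\Delta n$. The rank of an abelian group $\Gamma$ is $\dim_\Q\Gamma\otimes\Q$; we do not ask $\Gamma$ to be finitely
generated.

\begin{ThmA}
There is an absolute, effectively computable constant $C$ with the following property. Let $\pi:X\to A$ be a
non-constant morphism to an abelian variety, defined over $\Q(\mu_n)$, and let $\Gamma\subseteq A(\bar\Q)$ be a
subgroup of rank at most $r$. Then
\[
\#\{x\in X(\bar\Q):\ x\text{ is a Heegner point and }\pi(x)\in\Gamma\}\ \leq\ N^{C\cdot 9^r}.
\]
\end{ThmA}

In particular, a subgroup of rank $r$ of $E(\bar\Q)$ contains the images of at most $N_E^{O(9^r)}$ Heegner points.
This holds for $X_0(N_E)$ and for the Shimura curve attached to any quaternion order of level $N_E$, Eichler or not;
see Corollary \ref{coro-E}. Some power of the level is unavoidable (Example \ref{ex-lower}), but we make no claim that
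our exponent is the right one.

Section 1 collects the facts on Shimura curves that we need, and fixes an auxiliary prime $\ell$ of size polynomial in
$N$. The proof then has three parts.

Firstly, in Section 2, we count the points whose reduction at $\ell$ is ordinary. A suitable linear form in the
$\ell$-adic logarithms of the conjugates of $\pi(x)$ reduces to a rational function of $x$ on an Igusa curve. The
degree of this function is controlled by $\ell$ and $X$ alone, however large the degree of $\pi$ may be.

Secondly, in Section 3, we turn to supersingular reduction, where we have no such function. The main difficulty is to
limit the conductors of the points involved in a linear relation. We show that a relation between points of very
different conductors forces many alternating sums, indexed by cubes of Hecke neighbours, to vanish. We reduce these
identities modulo a carefully chosen ideal. The reduced points are described by the ideal classes of a definite
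quaternion order which is not maximal at the ramified prime $\ell$, and the Ramanujan bound shows that the cubes are
too evenly spread among these classes for the identities to hold. This argument (Proposition \ref{prop-conductors}) is
the principal novelty of the paper.

Thirdly, in Section 4, we bound the number of quadratic fields that can occur and assemble the estimates.

We close by indicating the origin of the ideas we borrow. The treatment of canonical lifts in Section 2 is a
quantitative form of the reciprocity functions of Buium--Poonen \cite{BP2}, and the formula behind it is familiar from
Bertolini--Darmon--Prasanna \cite{BDP} and Brooks \cite{Bro}. Reducing Heegner points at a non-split prime and
appealing to equidistribution on a definite quaternion algebra goes back to Vatsal \cite{Vat} and Cornut \cite{Cor}.
Separating different quadratic fields by intersecting their class fields is due to Rosen--Silverman \cite{RS} and
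K\"uhne \cite{Kuh}. Finally, we mention Baldi's extension \cite{Bal} of the finiteness theorem to isogeny classes, and
Geng's recent examples \cite{Gen} of Shimura parametrizations with a fibre consisting entirely of Heegner points.

\section{Shimura curves}

We write $\hat R=R\otimes\hat\Z$, and $G_M$ for the absolute Galois group of a field $M$. The functions $\varphi$ and
$\tau$ are Euler's function and the divisor function, and $\psi(m)=m\prod_{p\mid m}(1+1/p)$. All implied constants are
absolute and effectively computable.

\subsection{Shimura curves}

Fix a maximal order $\cO$ in $B$. An \emph{$\cO$-surface} is an abelian surface $S$ with an action of $\cO$; for
$\Delta=1$ it is the square of an elliptic curve. Morphisms between $\cO$-surfaces are always required to commute with
$\cO$. Pairs $(S,\eta)$, with $\eta:\cO/n\cO\simeq S[n]$ an isomorphism of $\cO$-modules, have a fine moduli scheme,
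which is a smooth curve over $\Z[1/N]$. After adding cusps when $\Delta=1$, we get a smooth projective curve
$\mathbf X$ (cf. \cite{Buz}, \cite{DT}). Its $\varphi(n)$ geometric components are defined over $F=\Q(\mu_n)$, and $X$
is one of them. If $g$ is the genus of $X$, the volume formula \cite[Ch. 39]{Voi} gives
\begin{equation}\label{eq-chi}
0<\chi:=2g-2+\#\{\text{cusps of }X\}\leq n^4\varphi(\Delta)/6 .
\end{equation}

\subsection{Heegner points and Galois action}\label{sec-galois}

A point $x=(S,\eta)$ of $\mathbf X(\bar\Q)$ is a Heegner point if $\End(S)$ is an order $R_c=\Z+cR_1$ in an imaginary
quadratic field $K$ with ring of integers $R_1$. We call $K$ the field of $x$ and $c$ its conductor, and the
discriminant of $R_c$ is the discriminant of $x$. We use the following classical facts (cf. \cite[Ch. 30 and 43]{Voi}).

The conductor is prime to $\Delta$. For $p\nmid\Delta$, the Tate module $T_pS$ is the sum of two copies of a free
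$R_c\otimes\Z_p$-module of rank one. An element $t\in\hat K^\times$ sends $x$ to the point $tx$ whose surface is
isogenous to $S$ with adelic Tate module $t\cdot TS$, and whose level structure is $t\circ\eta$. By Shimura's
reciprocity law, $G_K$ acts on the Heegner points with field $K$ through this action and the Artin map, suitably
normalized. The induced action of $\Pic(R_c)$ on the isomorphism classes of $\cO$-surfaces with endomorphism ring $R_c$
is free, and Eichler's count of optimal embeddings shows that it has at most $\tau(\Delta)$ orbits.

\begin{lemma}\label{lem-galois}
Let $K$ be an imaginary quadratic field.
\begin{enumerate}
\item The Heegner points of $X$ with field $K$ and given conductor form at most $N^5$ orbits under $G_{KF}$.
\item Let $\sigma\in G_{KF}$ and $\gamma\in G_\Q$. On the Heegner points with field $K$, the element
$\gamma\sigma\gamma^{-1}$ acts as $\sigma$ if $\gamma\in G_K$, and as $\sigma^{-1}$ otherwise.
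\end{enumerate}
\end{lemma}
\begin{proof}
A surface has at most $n^4$ level structures and $[KF:K]\leq n$, whence (1). In (2), the case $\gamma\in G_K$ is
clear. Otherwise, if $\sigma$ acts as $t$, then $\gamma\sigma\gamma^{-1}$ acts as $\bar t$. Since $\sigma$ fixes
$\mu_n$, the norm $t\bar t$ is the product of a rational number and an element of $\hat\Z^\times$ congruent to $1$
modulo $n$. So it acts trivially.
\end{proof}

\subsection{Modular parametrizations}\label{sec-param}

Let $J$ be the Jacobian of $X$, and fix a divisor $\xi$ on $X$ of degree one, with rational coefficients and defined
over $F$. The homomorphism $J\to A$ induced by $\pi$ is the composite of a surjection $\alpha:J\to A'$ with connected
kernel and a homomorphism $A'\to A$ with finite kernel, both defined over $F$. The latter embeds $A'(\bar\Q)\otimes\Q$
in $A(\bar\Q)\otimes\Q$, and there $\pi(x)$ and $\alpha(x-\xi)$ differ by a constant. So, at the cost of replacing $r$
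by $r+1$, we may place ourselves in the following situation, which we keep until the end of \S\ref{sec-proof}:
\begin{itemize}
\item $\alpha:J\to A$ is a non-zero quotient over $F$ with connected kernel;
\item $V=A(\bar\Q)\otimes\Q$, and $P:X(\bar\Q)\to V$ is the $G_F$-equivariant map $P(x)=\alpha(x-\xi)$;
\item $r\geq1$, and $\Gamma$ is a $\Q$-subspace of $V$ of dimension at most $r$.
\end{itemize}
We must bound the cardinality of the set $\Heeg(\Gamma)$ of Heegner points $x$ of $X$ with $P(x)\in\Gamma$.

The space $\Gamma$ need not be stable under Galois. The following variant of Minkowski's lemma makes up for this.

\begin{lemma}\label{lem-minkowski}
Let a finite abelian group $G$ act linearly on a $\Q$-vector space. Then an orbit of $G$ meets a subspace of dimension
at most $r$ in at most $3^r$ points.
\end{lemma}
\begin{proof}
The span of an orbit $Gv$ is isomorphic to a quotient ring of $\Q[G]$, with $v$ corresponding to $1$. This ring is a
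product of cyclotomic fields; let $\mathfrak M$ be its maximal order. The orbit consists of tuples of roots of unity.
These are pairwise incongruent modulo $3\mathfrak M$, since an algebraic integer all of whose conjugates have modulus
at most $2/3$ is zero. The subspace meets $\mathfrak M$ in a lattice of rank at most $r$, whose image in
$\mathfrak M/3\mathfrak M$ has at most $3^r$ elements.
\end{proof}

\subsection{Choice of an auxiliary prime}\label{sec-prime}

Let $C_0$ be a sufficiently large absolute integer. By Linnik's theorem \cite[Ch. 18]{IK} there is a prime
$\ell\equiv1\pmod{N^{C_02^r}}$ with
\begin{equation}\label{eq-ell}
N^{C_02^r}<\ell\leq N^{O(2^r)}.
\end{equation}
Put $Z=\ell^{20\cdot4^r}$. As $C_0$ is large, $\ell$ exceeds $5$, $\chi$, $N$ and any given absolute multiple of
$2^r$, and
\begin{equation}\label{eq-large}
8n^{2^{r+2}}<\ell^{1/2},\qquad (1+2\log_2Z)^{4r}\leq\ell^{1/2}.
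\end{equation}

Fix an embedding $\bar\Q\subset\C_\ell$, and let $W\subset\C_\ell$ be the ring of Witt vectors of $\bar\F_\ell$. Then
$F\subset\Q_\ell$, and $X$, $J$ and $A$ have good reduction over $\Z_\ell$. We keep the same letters for their smooth
models, and write $\bar X$ for the geometric special fibre and $\bar x$ for the reduction of a point $x$. Since
$\ell\equiv1\pmod n$, the Hecke correspondence $T_\ell$ preserves $X$. If $\Fr\in G_{\Q_\ell}$ is a Frobenius element,
the Eichler--Shimura relation reads $T_\ell=\Fr+\ell\Fr^{-1}$ on the $p$-adic Tate module of $J$, for $p\neq\ell$. So
$T_\ell$ preserves $\ker\alpha$ and acts on $A$.

Because $\ker\alpha$ is connected and $\ell>2$, pull-back by $\alpha$ is injective on invariant differentials modulo
$\ell$ (Raynaud; see \cite[Cor. 1.1]{Maz} or \cite[\S7.5, Thm. 4]{BLR}). We may thus fix an invariant differential on
$A/\Z_\ell$ whose pull-back $\omega$ to $X$ has non-zero reduction $\bar\omega$. Let $\log_\omega:V\to\C_\ell$ be the
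associated logarithm. It is $\Q$-linear, and $\log_\omega(P(y)-P(x))=\int_x^y\omega$ whenever $\bar x=\bar y$, the
integral being computed term by term on the residue disc.

The $\ell$-divisible group of an $\cO$-surface is the square of one of dimension $1$ and height $2$, which controls its
deformations by the Serre--Tate theorem. A Heegner point has ordinary reduction if $\ell$ splits in its field, and
supersingular reduction otherwise. Accordingly we write
\[
\Heeg(\Gamma)=\Heeg^{\mathrm{ord}}(\Gamma)\sqcup\Heeg^{\mathrm{ss}}(\Gamma).
\]

\section{Ordinary Heegner points}

\subsection{Serre--Tate coordinates}

We recall some facts from \cite{Kat}; see \cite{Bro} and \cite{DT} for $\Delta>1$. The completion of $X_W$ at an
ordinary point is a formal torus of dimension one. It has a multiplicative coordinate $q$, unique up to $q\mapsto q^u$
with $u\in\Z_\ell^\times$. If $x$ is a Heegner point in this residue disc, then $q(x)$ is a root of unity of order
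$\ell^\nu$, and we call $\nu$ the \emph{depth} of $x$. The point of depth $0$ is the canonical lift. The quotient by
the canonical subgroup lifts Frobenius, and is given by $q\mapsto q^\ell$ in suitable coordinates on the two discs.

By the Kodaira--Spencer isomorphism, the square of the Hasse invariant is a section $\mathfrak h$ of
$\Omega^1_{\bar X}(\mathrm{cusps})^{\otimes(\ell-1)}$. It has a double zero at each supersingular point and no other
zero, and its expansion at an ordinary point is $(dq/q)^{\ell-1}$. In particular, the number of supersingular points of
$\bar X$ is
\begin{equation}\label{eq-ss}
s_X=(\ell-1)\chi/2>2g-2.
\end{equation}

Let $\mathrm{Ig}\to\bar X$ be the smooth projective curve, possibly disconnected, obtained by extracting an
$(\ell-1)$-th root $\delta$ of $\mathfrak h$. This is a tame cover of degree $\ell-1$, \'etale away from the
supersingular points. For each point $\tilde x$ of $\mathrm{Ig}$ above an ordinary point we fix a coordinate
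$q=q_{\tilde x}$ with $\delta=dq/q$ at $\tilde x$. As $\tilde x$ runs over a fibre, these coordinates represent all the
choices of $q$ up to exponents $u\equiv1\pmod\ell$. Define a derivation $\theta$ by $\theta h=dh/\delta$, and rational
functions on $\mathrm{Ig}$ by
\[
f=\bar\omega/\delta,\qquad u_0=\theta^{\ell-2}f,\qquad u_1=\theta^{\ell-1}f.
\]

\begin{lemma}\label{lem-degree}
The functions $u_0$ and $u_1$ are non-constant on every component of $\mathrm{Ig}$, and have total degree at most
$\ell^3\chi$.
\end{lemma}
\begin{proof}
Locally $\theta=q\,d/dq$, so $\theta^\ell=\theta$. If $u_0$ or $u_1$ were constant on a component, then $\theta f=0$
there, and $f$ would be an $\ell$-th power. By \eqref{eq-ss} there is a supersingular point where $\bar\omega$ does
not vanish. The function $f^{\ell-1}=\bar\omega^{\ell-1}/\mathfrak h$ has order $-2$ at this point, hence order prime
to $\ell$ at the points above it. This is a contradiction.

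Away from the supersingular points, $f$ is regular and $\theta$ preserves regular functions; this includes the cusps,
where $\delta$ has simple poles. Above a supersingular point with local parameter $z$, normalize the valuation by
$\val(z)=1$. Then $\val(\delta/dz)=2/(\ell-1)$, so $\val(\theta^jf)\geq-j-2(j+1)/(\ell-1)\geq-2\ell$ for
$j\leq\ell-1$. The degree is thus at most $2\ell(\ell-1)s_X\leq\ell^3\chi$.
\end{proof}

Fix a primitive $\ell$-th root of unity $\zeta_0$.

\begin{lemma}\label{lem-integrals}
Let $\tilde x$ and $q=q_{\tilde x}$ be as above.
\begin{enumerate}
\item The number $-\ell^{-1}\sum_{\zeta\in\mu_\ell}\int_1^\zeta\omega$ is integral, and reduces to $u_0(\tilde x)$.
\item The function $U_{\tilde x}(q)=(\zeta_0-1)^{-1}\int_q^{\zeta_0q}\omega$ lies in $W[\zeta_0][[q-1]]$, and reduces to
the expansion of $u_1$ at $\tilde x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\omega=\bigl(\int_{\Z_\ell}q^j\,dm(j)\bigr)dq/q$ for a $W$-valued measure $m$ on $\Z_\ell$. For
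$\zeta\in\mu_\ell$ we have
\[
\int_q^{\zeta q}\omega=\int_{\Z_\ell^\times}\frac{\zeta^j-1}{j}\,q^j\,dm(j).
\]
Indeed, this is immediate for $\omega=q^jdq/q$ with $j\geq0$ an integer, and at each point of the disc both sides are
continuous for the $(q-1)$-adic topology on $W[[q-1]]\,dq/q$. Now let $j\in\Z_\ell^\times$. Then
$-\ell^{-1}\sum_\zeta(\zeta^j-1)/j=1/j$ is congruent to $j^{\ell-2}$, and $(\zeta_0^j-1)/(j(\zeta_0-1))$ is congruent
to $j^{\ell-1}$, modulo the maximal ideal. Both powers reduce to zero for $j\in\ell\Z_\ell$. As $\theta$ corresponds to
multiplication of the measure by $j$, the lemma follows.
\end{proof}

\subsection{Counting ordinary points}

\begin{prop}\label{prop-ord}
We have $\#\Heeg^{\mathrm{ord}}(\Gamma)\leq(r+2)(3\ell)^r\ell^3\chi$.
\end{prop}
\begin{proof}
We first note that, if $\lambda:V\to\C_\ell$ is $\Q$-linear, then the integral elements in a translate of
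$\lambda(\Gamma)$ have at most $\ell^r$ distinct reductions. Indeed, any $r+1$ integral elements of $\lambda(\Gamma)$
satisfy a linear relation with coprime integer coefficients, so their reductions are dependent over $\F_\ell$.

Suppose that $x$ has depth $0$, and for $\zeta\in\mu_\ell$ let $x_\zeta$ be the point of its disc with coordinate
$\zeta$. The quotient of each $x_\zeta$ by its canonical subgroup is the canonical lift $\Fr x$. The dual isogenies
account for $\ell$ of the points of $T_\ell(\Fr x)$, because $\ell\equiv1\pmod n$, and the remaining point is
$\Fr^2x$. Hence
\[
T_\ell(\Fr x)-\Fr^2x-\ell x=\sum_{\zeta\in\mu_\ell}(x_\zeta-x)
\]
as divisors. Put $\lambda_0=-\ell^{-1}\log_\omega\circ\,(T_\ell\Fr-\Fr^2-\ell)$. By Lemma \ref{lem-integrals} there is
a constant $\kappa$, coming from $\xi$, such that $\lambda_0(P(x))+\kappa$ is integral with reduction $u_0(\tilde x)$,
for any $\tilde x$ above $\bar x$. A canonical lift is determined by its reduction. So Lemma \ref{lem-degree} shows
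that $\Heeg^{\mathrm{ord}}(\Gamma)$ has at most $\ell^r\cdot\ell^3\chi$ points of depth $0$.

For $\nu\geq1$, choose $\sigma_\nu$ in the inertia group at $\ell$ with cyclotomic character $1+\ell^{\nu-1}$, and put
$\lambda_\nu=(\zeta_0-1)^{-1}\log_\omega\circ\,(\sigma_\nu-1)$. Then $\lambda_\nu(P(x))=0$ if $x$ has depth less than
$\nu$. If $x$ has depth $\nu$, there is a unique $\tilde x$ above $\bar x$ with
$q_{\tilde x}(x)^{\ell^{\nu-1}}=\zeta_0$. For this coordinate $q(\sigma_\nu x)=\zeta_0q(x)$, and therefore
\begin{equation}\label{eq-U}
\lambda_\nu(P(x))=U_{\tilde x}(q(x)).
\end{equation}
By Weierstrass preparation, $U_{\tilde x}$ takes any given value at no more than $e(\tilde x)$ points of the disc,
where $e(\tilde x)$ is the order of vanishing of $u_1-u_1(\tilde x)$ at $\tilde x$. The sum of the $e(\tilde x)$ over a
fibre of $u_1$ is at most $\ell^3\chi$. In particular, both sides of \eqref{eq-U} vanish for at most $\ell^3\chi$
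points $x$, all positive depths being counted together.

Consider the remaining points of $\Heeg^{\mathrm{ord}}(\Gamma)$ of positive depth. Those with distinct depths have
linearly independent images, as one sees by applying the $\lambda_\nu$, so at most $r$ depths occur. Fix one of them.
By \eqref{eq-U}, the points $\tilde x$ lie in at most $\ell^r$ fibres of $u_1$. The points $x$ of depth $\nu$ with
given $\tilde x$ lie in a single orbit of the inertia group, which acts on it through $(\Z/\ell^\nu\Z)^\times$. By
Lemma \ref{lem-minkowski} they have at most $3^r$ distinct images in $\Gamma$, so by \eqref{eq-U} there are at most
$3^re(\tilde x)$ of them. Each of the $r$ depths thus contributes at most $(3\ell)^r\ell^3\chi$ points.
\end{proof}

\section{Supersingular Heegner points}

\subsection{Points with a given image}\label{sec-fibres}

Let $L_0=W[1/\ell](\varpi_0)$, where $\varpi_0^{\ell+1}=\ell$, and let $L_\infty$ be the maximal pro-$\ell$ extension
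of $L_0$. Every supersingular Heegner point is defined over $L_\infty$. Indeed, its field $K$ is contained in $L_0$,
and the inertia group of $K$ at $\ell$ acts through $(R_1\otimes\Z_\ell)^\times/\Z_\ell^\times$. This group is
pro-$\ell$ if $\ell$ is ramified, and its prime-to-$\ell$ part has order $\ell+1$ if $\ell$ is inert.

\begin{lemma}\label{lem-torsion}
A torsion point of $A(L_\infty)$ which reduces to zero is itself zero.
\end{lemma}
\begin{proof}
Otherwise the formal group of $A$ has a point of order $\ell$ over $L_\infty$. It then has one over $L_0$, since a
pro-$\ell$ group acting on a non-zero finite $\F_\ell$-vector space has a non-zero fixed vector. In coordinates
$z=(z_1,\dots,z_d)$ over $W$ we can write $[\ell](z)=\ell h_1(z)+h_2(z_1^\ell,\dots,z_d^\ell)$, where $h_1$ and $h_2$
are integral, $h_1(z)=z$ up to terms of degree at least $2$, and $h_2(0)=0$. Let $z\neq0$ be a point over $L_0$, and let
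$\varpi_0^i$ be the exact power of $\varpi_0$ dividing it. If $i\geq2$, then $\ell i>\ell+1+i$, so the term $\ell z$
dominates and $[\ell](z)\neq0$. If $i=1$, write $z\equiv\varpi_0w\pmod{\varpi_0^2}$, with $w\in W^d$ non-zero modulo
$\ell$. Then
\[
[\ell](z)\equiv\varpi_0^\ell w'+\varpi_0^{\ell+1}w\pmod{\varpi_0^{\ell+2}}
\]
for some $w'\in W^d$. This is non-zero whether or not $\ell$ divides $w'$.
\end{proof}

Let $s\in\bar X(\bar\F_\ell)$ and choose a lift $x_s\in X(W)$. On the residue disc of $s$, with parameter $z$ centred at
$x_s$, the map $x\mapsto\alpha(x-x_s)$ to the formal group is given by series $z_1(z),\dots,z_d(z)$ in $zW[[z]]$. Since
$\omega$ is an integral combination of the $dz_i$,
\begin{equation}\label{eq-order}
\text{the reduction of some $z_i(z)$ has order of vanishing at most }1+\ord_s\bar\omega .
\end{equation}

\begin{prop}\label{prop-fibre}
Each $v\in V$ is the image under $P$ of at most $\ell\chi$ supersingular Heegner points.
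\end{prop}
\begin{proof}
If two such points $x$, $x'$ reduce to $s$, then $\alpha(x-x')=0$ by Lemma \ref{lem-torsion}. By \eqref{eq-order} and
Weierstrass preparation, at most $1+\ord_s\bar\omega$ of them reduce to $s$. The total is at most
$s_X+2g-2\leq\ell\chi$.
\end{proof}

\subsection{Choice of quaternion orders}\label{sec-orders}

Let $L\subset L_\infty$ be a finite extension of $L_0$, with ring of integers $O_L$ and uniformizer $\varpi$, and let
$S_0$ be an $\cO$-surface over $O_L$ with supersingular reduction. Put $\cR_i=\End(S_0\bmod\varpi^i)$. Then $\cR_1$ is
a maximal order in the definite quaternion algebra $B'$ of discriminant $\ell\Delta$, and
$\cR_1\otimes\Z_p=\End_\cO(T_pS_0)$ for $p\neq\ell$. By the Serre--Tate theorem, $\cR_i$ is an order which agrees with
$\cR_1$ away from $\ell$, and $\cR_i\otimes\Z_\ell$ is the endomorphism ring modulo $\varpi^i$ of the associated formal
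group of dimension one. Let $e_i=[\hat\cR_1^\times:\hat\cR_i^\times]$.

\begin{lemma}\label{lem-index}
There is an $i$ with $\ell\leq e_i\leq\ell^5$.
\end{lemma}
\begin{proof}
The obstruction to lifting an endomorphism from $O_L/\varpi^i$ to $O_L/\varpi^{i+1}$ is additive, and lies in a group
killed by $\ell$. So $\ell\cR_i\subseteq\cR_{i+1}$, and $e_{i+1}\leq\ell^4e_i$. The intersection of the rings
$\cR_i\otimes\Z_\ell$ is the endomorphism ring of a formal group of dimension one in characteristic zero, hence is
commutative. So the $e_i$ are unbounded. Take the first $i$ with $e_i\geq\ell$.
\end{proof}

\begin{remark}
For canonical liftings these rings were computed by Gross \cite{Gro}. They are the sums of a maximal quadratic order
and a power of the maximal ideal of the local division algebra, that is, the orders studied by
Hijikata--Pizer--Shemanske \cite{HPS}. We need only the estimate of the lemma, but for arbitrary liftings.
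\end{remark}

Fix such an $i$, and put $\fa=(\varpi^i)$, $\cR=\cR_i$ and $e=e_i$. Give $\Omega=B'^\times\backslash\hat B'^\times$ its
invariant probability measure. An element $b\in\hat B'^\times$ with $b_\ell=1$ defines an $\cO$-surface related to $S_0$
by an isogeny of degree prime to $\ell$, with Tate modules $b_pT_pS_0$. By the Serre--Tate theorem and weak
approximation, this identifies the class set $\Omega/\hat\cR^\times$ with the set of isomorphism classes over
$O_L/\fa$ of such surfaces. Reduction modulo $\varpi$ is the projection to $\Omega/\hat\cR_1^\times$. By Eichler's mass
formula \cite[Ch. 25 and 26]{Voi}, the masses of $\cR_1$ and $\cR$ are
\[
M_1=(\ell-1)\varphi(\Delta)/12,\qquad M=eM_1 .
\]
Thus a class of $\cR_1$ has measure at most $1/M_1$, and a class of $\cR$ has measure between $1/(12M)$ and $1/M$.
Note that $12M\leq\ell^7$.

Since $\cR$ contains $\Z$ and is maximal away from $\ell$, the group
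$\Q_{>0}\backslash\hat\Q^\times/\nrd(\hat\cR^\times)$ has order $1$ or $2$. We call \emph{components} of $\Omega$ the
fibres of the reduced norm map to this group.

\subsection{Cubes of Hecke neighbours}\label{sec-cubes}

Let $1\leq k\leq r$, and let $m_1,\dots,m_k\geq Z$ be pairwise coprime integers prime to $\ell\Delta$. For $p\mid m_j$,
identify $\cR\otimes\Z_p$ with $\mathrm M_2(\Z_p)$. Let $\mathcal N_j\subset\prod_{p\mid m_j}\GL_2(\Q_p)$ be a set of
matrices representing the $\psi(m_j)$ sublattices of $\prod_{p\mid m_j}\Z_p^2$ with cyclic quotient of order $m_j$. We
view $\mathcal N_j$ inside $\hat B'^\times$. All the products $a_1\cdots a_k$ with $a_j\in\mathcal N_j$ lie in the same
component $\Omega^0$. Let $Y=\Omega^0/\hat\cR^\times$, and let $\mu$ be the measure on $\Omega^0$, or on $Y$, rescaled to
have total mass $1$.

Choose $a_{j,0},a_{j,1}\in\mathcal N_j$, for $j=1,\dots,k$, uniformly and independently at random. For
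$\eps\in\{0,1\}^k$ put $a_\eps=\prod_ja_{j,\eps_j}$, and let $[a_\eps]$ be its class in $Y$.

\begin{prop}\label{prop-mixing}
For every subset $\mathcal T\subseteq Y^{\{0,1\}^k}$, the probability that $([a_\eps])_\eps$ belongs to $\mathcal T$ is
at most $\mu^{\otimes2^k}(\mathcal T)+1/\ell$.
\end{prop}
\begin{proof}
Let $h:Y\to[-1,1]$ have mean zero, and extend it by zero to $\Omega$. For $\gamma\in\Omega$ set
\[
Q(\gamma)=\E\prod_\eps h(\gamma a_\eps).
\]
This is the $2^k$-th power of the box norm of the function $(a_1,\dots,a_k)\mapsto h(\gamma a_1\cdots a_k)$ on
$\prod_j\mathcal N_j$. In particular $Q\geq0$. Moreover $Q$ is right invariant under $\hat\cR^\times$, so that
$Q(1)\leq\ell^7\int_\Omega Q$.

To estimate the integral, fix the $a_{j,0}$ and $a_{j,1}$, and put $b_j=a_{j,0}^{-1}a_{j,1}$. Its reduced norm is a unit
at the primes dividing $m_j$, so $b_j$ preserves $\Omega^0$. If $i_j$ is the largest divisor of $m_j$ modulo which the
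two sublattices agree, then the elementary divisors of $b_j$ have ratio $d_j=(m_j/i_j)^2$. For $0\leq j\leq k$ define
\[
h_j(\gamma)=\prod_{\eps\in\{0,1\}^j}h(\gamma b_1^{\eps_1}\cdots b_j^{\eps_j}),\qquad I_j=\int_{\Omega^0}h_j\,d\mu .
\]
Then $I_0=0$ and $h_j(\gamma)=h_{j-1}(\gamma)h_{j-1}(\gamma b_j)$. The function $h_{j-1}$ is invariant under the unit
group of the order obtained from $\cR$ by imposing Eichler level $d_1\cdots d_{j-1}$, and this group has the same
reduced norms as $\hat\cR^\times$. So $h_{j-1}-I_{j-1}$, extended by zero outside $\Omega^0$, is orthogonal to all the
functions which factor through the reduced norm. By the Jacquet--Langlands correspondence, it lies in a sum of
representations attached to cusp forms of weight $2$. It is spherical at the primes dividing $m_j$, where these
representations are tempered by the Ramanujan bound in weight $2$. A normalized tempered spherical function is at most
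$(t+1)p^{-t/2}$ in absolute value at distance $t$ in the tree of $\mathrm{PGL}_2(\Q_p)$. Therefore
$|I_j-I_{j-1}^2|\leq\tau(d_j)d_j^{-1/2}$. As $|I_j|\leq1$, we get
\[
\Bigl|\int_\Omega\prod_\eps h(\gamma a_\eps)\,d\gamma\Bigr|\leq|I_k|\leq\sum_{j=1}^k\tau(d_j)d_j^{-1/2},
\]
where the first inequality comes from translating $\gamma$ by $\prod_ja_{j,0}$. A given value of $i_j$ has probability
at most $1/i_j$. So the expectation of the $j$-th term is at most $\tau(m_j)\tau(m_j^2)/m_j\ll m_j^{-1/2}$, and we
conclude that
\[
Q(1)\leq\ell^8Z^{-1/2}=\ell^{8-10\cdot4^r},\qquad\text{whence}\qquad Q(1)^{1/2^k}\leq\ell^{-7\cdot2^k-2}.
\]

The Gowers--Cauchy--Schwarz inequality \cite[App. B]{GT} bounds $|\E\prod_\eps f_\eps(a_\eps)|$ by the product of the
box norms of the functions $f_\eps$. Given a tuple $(y_\eps)$, consider $\E\prod_\eps\mathbf 1_{y_\eps}([a_\eps])$, and
replace the factors by the constants $\mu(y_\eps)$ one at a time. By the estimate above, applied to
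$h=\mathbf 1_{y_\eps}-\mu(y_\eps)$, the probability that $([a_\eps])=(y_\eps)$ differs from $\prod_\eps\mu(y_\eps)$ by
at most $2^k\ell^{-7\cdot2^k-2}$. It remains to sum over $\mathcal T$, using $\#Y\leq\ell^7$ and $2^k\leq\ell$.
\end{proof}

Write $|\eps|=\sum_j\eps_j$. Let $\mathcal T_A$ be the set of tuples $(y_\eps)\in Y^{\{0,1\}^k}$ for which there are
points $x_\eps\in X(O_L)$ such that the surface of $x_\eps$ has class $y_\eps$ modulo $\fa$, and
$\alpha\bigl(\sum_\eps(-1)^{|\eps|}x_\eps\bigr)$ is torsion.

\begin{lemma}\label{lem-thin}
We have $\mu^{\otimes2^k}(\mathcal T_A)\leq7n^{2^{k+2}}/\ell$.
\end{lemma}
\begin{proof}
Call $y\in Y$ \emph{bad} if its reduction modulo $\varpi$ is the surface of a zero of $\bar\omega$, and \emph{good}
otherwise. By \eqref{eq-chi}, the bad classes have measure at most $2\chi/M_1\leq5n^4/\ell$.

Fix the $y_\eps$ for $\eps\neq0$. We count the good classes $y_0$ which complete them to an element of $\mathcal T_A$.
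For each $\eps\neq0$ there are at most $n^4$ possibilities for $x_\eps$ modulo $\fa$, and there are $s_X$ possibilities
for $s=\bar x_0$. We claim that these data determine $y_0$. Let $(x_\eps)$ and $(x'_\eps)$ be two tuples with the same
data. The point $\alpha\bigl(\sum_\eps(-1)^{|\eps|}(x_\eps-x'_\eps)\bigr)$ is torsion and reduces to zero, so it
vanishes by Lemma \ref{lem-torsion}. Hence $\alpha(x_0-x_0')$ is zero modulo $\fa$. As $\bar\omega$ does not vanish at
$s$, \eqref{eq-order} shows that one of the series $z_i(z)$ has a unit as linear coefficient. It follows that
$x_0\equiv x'_0\pmod\fa$, which proves the claim.

Each class has $\mu$-measure at most $2/M$, and $s_X\leq n^4M_1$ by \eqref{eq-chi} and \eqref{eq-ss}. So the good
completions have measure at most $n^{4(2^k-1)}\cdot2s_X/M\leq2n^{2^{k+2}}/e$. Since $e\geq\ell$, we are done.
\end{proof}

\subsection{Conductors in a linear relation}

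\begin{lemma}\label{lem-coprime}
Let $1\leq s\leq r$, and let $f_1,\dots,f_s\geq Z^{3r}$ be integers. There are pairwise coprime integers
$m_1,\dots,m_k\geq Z$, with $k\leq s$ and each with at most $2\log_2Z$ distinct prime factors, such that every $m_j$
divides some $f_i$ and every $f_i$ is divisible by some $m_j$.
\end{lemma}
\begin{proof}
For each $f_i$ divisible by a prime power $\geq Z$, choose one such prime $p$, and put in our list the least power of
$p$ which is $\geq Z$, unless it is already there. The other $f_i$ have all their prime power divisors smaller than
$Z$. So they are still at least $Z^{2r}$ after the chosen primes have been removed from them.

Now run through the unused primes in increasing order, collecting them in a set $\Sigma$ until the $\Sigma$-part of one
of the remaining $f_i$ is at least $Z$. At that moment the $\Sigma$-part of every remaining $f_i$ is less than $Z^2$.
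Add to the list a $\Sigma$-part which is at least $Z$, discard the corresponding $f_i$, and continue with a new, empty
set $\Sigma$. Each round costs the other $f_i$ a factor smaller than $Z^2$, so the process goes on until all of them
have been discarded.
\end{proof}

\begin{prop}\label{prop-conductors}
Let $x,x_1,\dots,x_s$, with $1\leq s\leq r$, be supersingular Heegner points of $X$ with the same field $K$, whose
conductors $c,c_1,\dots,c_s$ have the same $\ell$-adic valuation. If $P(x)$ lies in the span of
$P(x_1),\dots,P(x_s)$, then $c/\gcd(c,nc_i)<Z^{3r}$ for some $i$.
\end{prop}
\begin{proof}
Suppose not, and apply Lemma \ref{lem-coprime} to the integers $f_i=c/\gcd(c,nc_i)$. They are prime to $\ell\Delta$,
and hence so are $m_1,\dots,m_k$. Define subgroups of $\hat K^\times$ by
\[
H_j=\prod_{p\mid m_j}\bigl\{t\in(R_1\otimes\Z_p)^\times:\ t\equiv1\bmod c/m_j\bigr\}.
\]
If $m_j$ divides $f_i$, then $\val_p(c/m_j)\geq\val_p(nc_i)$ for all $p\mid m_j$. Consequently $H_j$ fixes $x_i$, level
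structure included, and its norms are congruent to $1$ modulo $n$. So each $H_j$ acts through elements of $G_{KF}$, and
each $x_i$ is fixed by one of these commuting groups. Given $t_{j,0},t_{j,1}\in H_j$, the operator
$\prod_j(t_{j,0}-t_{j,1})$ therefore kills every $P(x_i)$, and hence kills $P(x)$. In other words, writing
$t_\eps=\prod_jt_{j,\eps_j}$,
\begin{equation}\label{eq-cube}
\alpha\Bigl(\sum_\eps(-1)^{|\eps|}\,t_\eps x\Bigr)\ \text{ is torsion.}
\end{equation}

Choose a finite extension $L\subset L_\infty$ of $L_0$ over which $x$ is defined, and let $S/O_L$ be the surface of
$x$. The torsion of $S$ of order prime to $\ell$ is constant, so the points $t_\eps x$ are defined over $O_L$ as well.
Put $m=m_1\cdots m_k$. For $p\mid m$ write $T_pS=\Lambda_p^2$, with $\Lambda_p$ free of rank one over
$R_c\otimes\Z_p$. Let $S_0/O_L$ be the isogenous surface obtained by replacing each $\Lambda_p$ by
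$\Lambda'_p=R_{c/m}\Lambda_p$. We apply \S\ref{sec-orders} and \S\ref{sec-cubes} to $S_0$ and the integers $m_j$.

The lattice $\prod_{p\mid m_j}\Lambda_p$ has cyclic quotient of order $m_j$ in $\prod_{p\mid m_j}\Lambda_p'$, and $H_j$
preserves the larger lattice. So the $H_j$-orbit of the smaller one corresponds to a subset of $\mathcal N_j$, of
cardinality $[\hat R_{c/m_j}^\times:\hat R_c^\times]\geq\varphi(m_j)$. If all the $a_{j,0}$ and $a_{j,1}$ lie in these
subsets, then $[a_\eps]$ is the class of the surface of $t_\eps x$ for suitable $t_{j,0}$ and $t_{j,1}$. In that case
$([a_\eps])\in\mathcal T_A$ by \eqref{eq-cube}.

If $m_j$ has $w$ distinct prime factors, then $\varphi(m_j)/\psi(m_j)\geq(\varphi(m_j)/m_j)^2\geq(1+w)^{-2}$. By
\eqref{eq-large}, the probability that $([a_\eps])\in\mathcal T_A$ is thus at least
\[
\prod_{j=1}^k\Bigl(\frac{\varphi(m_j)}{\psi(m_j)}\Bigr)^2\geq(1+2\log_2Z)^{-4r}\geq\ell^{-1/2}.
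\]
On the other hand, by Proposition \ref{prop-mixing}, Lemma \ref{lem-thin} and \eqref{eq-large}, it is at most
$8n^{2^{r+2}}/\ell<\ell^{-1/2}$. This contradiction proves the proposition.
\end{proof}

\begin{corol}\label{coro-conductors}
For each imaginary quadratic field $K$, the points $x\in\Heeg^{\mathrm{ss}}(\Gamma)$ with field $K$ and $P(x)\neq0$ have
at most $3r(r+1)n^2Z^{6r}$ distinct conductors.
\end{corol}
\begin{proof}
Let $x$ be such a point, with conductor $c$ and $\nu=\val_\ell(c)\geq3$. The group
$(R_{\ell^{\nu-3}}\otimes\Z_\ell)^\times$ acts through $G_{KF}$, and fixes the points with field $K$ whose conductor has
valuation at most $\nu-3$. The orbit of $x$ under it has at least as many elements as the kernel of
$\Pic(R_c)\to\Pic(R_{c/\ell^3})$, hence at least $\ell^3/3>\ell\chi$. By Proposition \ref{prop-fibre} the group does not
fix $P(x)$, which is therefore not in the span of the images of those points. If there were $3r+4$ valuations
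$\nu_0<\dots<\nu_{3r+3}$, then points with valuations $\nu_3,\nu_6,\dots,\nu_{3r+3}$ would give $r+1$ independent
elements of $\Gamma$. So at most $3(r+1)$ valuations occur.

Fix one of them, and list the corresponding points by non-decreasing conductor. Select those whose image is not in the
span of the previous images. This gives points $x_1,\dots,x_s$, with $s\leq r$, of conductors $c_1,\dots,c_s$. If $x$ is
any point of the list and $c$ is its conductor, then $P(x)$ lies in the span of those $P(x_i)$ with $c_i\leq c$. By
Proposition \ref{prop-conductors}, one of these satisfies
\[
c_i/\gcd(c,c_i)\leq c/\gcd(c,c_i)\leq nZ^{3r}.
\]
This leaves at most $r(nZ^{3r})^2$ possibilities for $c$.
\end{proof}

\section{Applications}

\subsection{Proof of Theorem A}\label{sec-proof}

It remains to control the quadratic fields.

\begin{lemma}\label{lem-fields}
There is a set of at most $r+1$ imaginary quadratic fields such that every $x\in\Heeg^{\mathrm{ss}}(\Gamma)$ whose field
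is not in this set has discriminant $D$ with $|D|\ll(2^rn\ell\chi)^4$.
\end{lemma}
\begin{proof}
Let $V_K\subseteq V$ be the span of the images of all the Heegner points of $X$ with field $K$. Choose fields
$K_1,\dots,K_s$, with $s\leq r$, such that $P(\Heeg^{\mathrm{ss}}(\Gamma))\subseteq V_{K_1}+\dots+V_{K_s}$. Let
$x\in\Heeg^{\mathrm{ss}}(\Gamma)$ have conductor $c$ and field $K$ different from all the $K_i$, and put
$F'=FKK_1\cdots K_s$.

The group $G_{F'}$ acts on $V_K\otimes\C$ and on each $V_{K_i}\otimes\C$ as a sum of characters of finite order. A
character $\rho$ which occurs in $P(x)$ occurs in $V_K\otimes\C$ and in some $V_{K_i}\otimes\C$. Take $\gamma\in G_K$
acting non-trivially on $K_i$. Lemma \ref{lem-galois} (2), applied to the two fields, gives
$\rho(\sigma)=\rho(\gamma\sigma\gamma^{-1})=\rho(\sigma)^{-1}$ for $\sigma\in G_{F'}$. Hence $P(\sigma^2x)=P(x)$ for all
$\sigma\in G_{F'}$. The image of $G_{F'}$ in $\Pic(R_c)$ has index at most $2^rn$, so Proposition \ref{prop-fibre}
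yields
\[
\frac{\#\Pic(R_c)}{\#\Pic(R_c)[2]}\leq2^rn\ell\chi .
\]
By genus theory the denominator is $\ll|D|^{1/12}$. Tatuzawa's theorem \cite{Tat} states that, for each $\epsilon>0$,
Siegel's bound $\#\Pic(R_1)\geq c(\epsilon)|\mathrm{disc}\,K|^{1/2-\epsilon}$ holds with an effective constant for all
imaginary quadratic $K$ with at most one exception. Take $\epsilon=1/6$, and add the exceptional field to our set. For
the other fields, $\#\Pic(R_c)\geq\varphi(c)\,\#\Pic(R_1)/3\gg|D|^{1/3}$, and the lemma follows.
\end{proof}

We can now conclude. By Proposition \ref{prop-fibre}, at most $\ell\chi$ supersingular Heegner points have $P(x)=0$. By
Lemma \ref{lem-fields} and Corollary \ref{coro-conductors}, the number of discriminants of the other points of
$\Heeg^{\mathrm{ss}}(\Gamma)$ is
\[
\ll(2^rn\ell\chi)^4+r(r+1)^2n^2Z^{6r}.
\]
The points of a given discriminant, with field $K$, form at most $N^5$ orbits under $G_{KF}$ by Lemma
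\ref{lem-galois}, and this group acts on each orbit through a finite abelian quotient. By Lemma \ref{lem-minkowski} and
Proposition \ref{prop-fibre}, each orbit contains at most $3^r\ell\chi$ points of $\Heeg^{\mathrm{ss}}(\Gamma)$. Adding
the ordinary points (Proposition \ref{prop-ord}) and using \eqref{eq-ell}, we find
\[
\#\Heeg(\Gamma)\leq\ell^{O(r4^r)}\leq N^{O(r8^r)}\leq N^{O(9^r)}.
\]
In view of the reduction made in \S\ref{sec-param}, this proves Theorem A. \qed

\subsection{Elliptic curves}

For an order $\mathcal S$ in $B$, let $X_{\mathcal S}/\Q$ be the (compactified) Shimura curve of level
$\hat{\mathcal S}^\times$. It need not be geometrically connected.

\begin{corol}\label{coro-E}
There is an absolute, effectively computable constant $C'$ with the following property. Let $E/\Q$ be an elliptic curve
of conductor $N_E$, let $\mathcal S$ be any order of reduced discriminant $N_E$ in an indefinite rational quaternion
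algebra, and let $\pi:X_{\mathcal S}\to E$ be a morphism over $\Q$ which is non-constant on each geometric component.
Then at most $N_E^{C'9^r}$ Heegner points of $X_{\mathcal S}$ are sent into any given subgroup of rank $r$ of
$E(\bar\Q)$.
\end{corol}
\begin{proof}
Choose a maximal order $\cO\supseteq\mathcal S$, and take $n=N_E$. The index of $\mathcal S$ in $\cO$ divides $n$, so
$\mathcal S\supseteq\Z+n\cO$. We obtain a surjection $\mathbf X\to X_{\mathcal S}$ over $\Q$, under which the preimage of
a Heegner point consists of Heegner points. Apply Theorem A to each of the $\varphi(n)$ components of $\mathbf X$,
noting that $N\leq N_E^2$.
\end{proof}

This applies in particular to $\Gamma=E(L)$, for any algebraic extension $L/\Q$ over which $E$ has rank $r$. The bound
is independent of $L$.

\subsection{Final remarks}

Theorem A bounds the number of points, and not their discriminants. No bound of the latter kind is possible, since every
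Heegner point has its image in a group of rank at most one. The number of points does grow with the level.

\begin{example}\label{ex-lower}
Let $\Delta=1$, let $n$ be a multiple of $11$, and let $\pi$ be the projection from $X(n)$ to the elliptic curve
$X_0(11)$. It has degree $\gg n^3$ and is unramified away from the cusps. The subgroup generated by a single Heegner
point of $X_0(11)$ thus contains the images of $\gg N^3$ Heegner points.
\end{example}

We do not know of examples where the exponent has to grow with the rank. In our argument the growth comes from the size
of the auxiliary prime and from the $2^k$ vertices of the cubes in \S\ref{sec-cubes}. We expect the following
strengthening, which we have not been able to prove.

\begin{conjecture}
There is an absolute constant $C$ such that, in the setting of Theorem A, the number of Heegner points sent into
$\Gamma$ is at most $C^{r+1}N^C$.
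\end{conjecture}

\begin{thebibliography}{DGH}

\bibitem[Bal]{Bal} G. Baldi, \emph{On a conjecture of Buium and Poonen}, Ann. Inst. Fourier \textbf{70} (2020).

\bibitem[BDP]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin
$L$-series}, Duke Math. J. \textbf{162} (2013).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Bro]{Bro} E. H. Brooks, \emph{Shimura curves and special values of $p$-adic $L$-functions}, Int. Math. Res.
Not. (2015).

\bibitem[BP1]{BP1} A. Buium and B. Poonen, \emph{Independence of points on elliptic curves arising from special points
on modular and Shimura curves, I: global results}, Duke Math. J. \textbf{147} (2009).

\bibitem[BP2]{BP2} A. Buium and B. Poonen, \emph{Independence of points on elliptic curves arising from special points
on modular and Shimura curves, II: local results}, Compos. Math. \textbf{145} (2009).

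\bibitem[Buz]{Buz} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. \textbf{87} (1997).

\bibitem[Cor]{Cor} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[DT]{DT} F. Diamond and R. Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math.
\textbf{115} (1994).

\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math.
\textbf{194} (2021).

\bibitem[Gen]{Gen} J. Geng, \emph{CM fibers of Shimura parametrizations and thirteen proofs of the class number one
theorem}, arXiv:2610.16953.

\bibitem[GT]{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010).

\bibitem[Gro]{Gro} B. H. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. \textbf{84} (1986).

\bibitem[HPS]{HPS} H. Hijikata, A. Pizer and T. Shemanske, \emph{Orders in quaternion algebras}, J. Reine Angew. Math.
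\textbf{394} (1989).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Kat]{Kat} N. Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math.
\textbf{868}, Springer, 1981.

\bibitem[K\"uh]{Kuh} L. K\"uhne, \emph{Intersections of class fields}, Acta Arith. \textbf{198} (2021).

\bibitem[Maz]{Maz} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978).

\bibitem[MP]{MP} M. R. Murty and H. Pasten, \emph{Modular forms and effective Diophantine approximation}, J. Number
Theory \textbf{133} (2013).

\bibitem[NS]{NS} J. Nekov\'a\v r and N. Schappacher, \emph{On the asymptotic behaviour of Heegner points}, Turkish J.
Math. \textbf{23} (1999).

\bibitem[PT]{PT} J. Pila and J. Tsimerman, \emph{Independence of CM points in elliptic curves}, J. Eur. Math. Soc.
\textbf{24} (2022).

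\bibitem[RS]{RS} M. Rosen and J. H. Silverman, \emph{On the independence of Heegner points associated to distinct
quadratic imaginary fields}, J. Number Theory \textbf{127} (2007).

\bibitem[Tat]{Tat} T. Tatuzawa, \emph{On a theorem of Siegel}, Japan. J. Math. \textbf{21} (1951).

\bibitem[Vat]{Vat} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002).

\bibitem[Voi]{Voi} J. Voight, \emph{Quaternion algebras}, Grad. Texts in Math. \textbf{288}, Springer, 2021.

\end{thebibliography}

\end{document}
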